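# Exact asymptotic minimax risk for high-dimensional linear regression over $\ell_q$-balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $y=X\beta+\sigma w$ be a Gaussian linear model with $n$ observations and $d$ covariates, where $\beta$ lies in an $\ell_q$-ball $\mathbb B_q(R)$ with $q\in[0,1]$. Raskutti, Wainwright and Yu found the minimax rate $R(\sigma^2\log d/n)^{1-q/2}$ up to design-dependent factors. We determine the risk up to a factor $1+o(1)$. For Gaussian designs whose covariance has unit diagonal and bounded operator norm, the minimax prediction risk is asymptotic to
$$\Big(\sigma^q+\tfrac q2\,R\,(2L/n)^{1-q/2}\Big)^{2/q}-\sigma^2,$$
where $L$ is the logarithm of the ratio of $d$ to the effective sparsity. For $q>0$ this holds at every noise level, including zero. For $s$-sparse vectors the formula becomes $\sigma^2((d/s)^{2s/n}-1)$, and it remains valid when $n$ is proportional to $s\log(d/s)$. For fixed designs with bounded upper sparse eigenvalues, in the regime where the risk is $o(\sigma^2)$, the risk is asymptotic to $R(2\sigma^2L/n)^{1-q/2}$. Neither result needs a lower eigenvalue condition.

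## 1 Introduction

Sparsity makes regression possible with far more covariates than observations, and the resulting minimax rates have been known for about fifteen years. A rate, however, cannot separate two procedures whose errors differ by a constant factor. Nor can it tell whether the condition numbers that appear in the bounds reflect a real effect of correlation.

Exact asymptotics answer such questions. They are classical for the normal sequence model, but in regression they have been confined to hard sparsity, nearly orthogonal designs and large samples. This paper removes these three restrictions. We find that bounded correlation has no first-order effect on the prediction risk, and that at high signal-to-noise ratio the risk departs from the sequence-model formula in an explicit way.

### 1.1 Problem set-up

We observe $X\in\mathbb R^{n\times d}$ and
$$y=X\beta+\sigma w,\qquad w\sim N(0,I_n).$$

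**Sparsity constraints.** For $q\in(0,1]$, let $\mathbb B_q(R)=\{\beta:\sum_j|\beta_j|^q\le R\}$. For $q=0$, the radius $R$ is a positive integer, and $\mathbb B_0(R)$ consists of the vectors with at most $R$ nonzero entries. We write $\beta_S$ for $\beta$ with the entries outside $S$ set to zero.

**Loss functions.** In a *Gaussian design*, the rows of $X$ are i.i.d. $N(0,\Gamma)$ and independent of $w$. In a *fixed design*, we put $\Gamma=X^TX/n$. In both cases $\|u\|_\Gamma^2=u^T\Gamma u$, and the minimax prediction risk is
$$\mathcal M=\inf_{\widehat\beta}\ \sup_{\beta\in\mathbb B_q(R)}\mathbb E\|\widehat\beta-\beta\|_\Gamma^2 .$$
For a Gaussian design the expectation includes $X$. When $\Gamma=I$, this is also the minimax $\ell_2$-risk. Estimators take values in $\mathbb R^d$ and may depend on $(q,R,\sigma,\Gamma)$.

### 1.2 Main contributions and related work

Raskutti, Wainwright and Yu [16] proved that the $\ell_2$- and prediction risks have order $R(\sigma^2\log d/n)^{1-q/2}$ for suitably regular designs, including correlated Gaussian ensembles. Their upper and lower bounds differ by numerical constants and by powers of a restricted condition number. Theorem 1 below gives the exact asymptotic prediction risk for Gaussian ensembles, and Theorem 2 gives it for fixed designs.

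The rates of [16] were refined by Rigollet and Tsybakov [19] and by Wang et al. [22]. Ye and Zhang [24] proved lower bounds for $\ell_p$-losses for all designs, and showed that the Lasso attains their order. For $s$-sparse vectors and the worst Gaussian design, Verzelen [21] showed that the risk has the form $C_1\sigma^2xe^{C_2x}$ with $x=s\log(d/s)/n$, where both constants differ between his upper and lower bounds. For bounded $x$ we identify the risk as $\sigma^2(e^{2x}-1)$.

Exact constants go back to Donoho and Johnstone [4] for orthogonal designs. For $q=0$, nearly orthogonal designs and $x\to0$, the value $2\sigma^2x$ was obtained by Su and Candès [20]; see also Bellec [2]. Guo, Ghosh, Weng and Maleki [7] established it for the expected loss under isotropic Gaussian design, and noted that more general fixed designs remained open. Donoho, Johnstone, Maleki and Montanari [5] computed the worst-case risk of the Lasso over $\ell_q$-balls, but did not optimize over all estimators.

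The closest work at high signal-to-noise ratio is Bayesian. Reeves, Xu and Zadik [18] treat binary signals, and Luneau, Barbier and Macris [13] treat i.i.d. priors with finitely many amplitudes, in both cases for $\Gamma=I$. In their ranges of parameters, these results give our lower bound for $q=0$ and $\Gamma=I$. The minimum in Lemma 1 below is the counterpart of the mutual information formula in [13]. To our knowledge, the formula for $q>0$, the matching upper bounds uniformly over the ball, and the exact constants for correlated designs are new.

Section 2 states the results and Section 3 draws some consequences. Section 4 contains the proofs, with three technical arguments placed in the appendices.

## 2 Main results

Limits are taken along a sequence of problems in which $q$ is fixed and all other parameters may vary. Given $L>0$, put
$$\tau=\frac{2L}{n},\qquad t=R\,\tau^{1-q/2},\qquad s=\begin{cases}R,&q=0,\\ \tau^{-1}\min\{1,\ t/\sigma^q\},&q>0.\end{cases}$$
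We call $s$ the effective sparsity.

**Assumption 1 (Scaling).** We have $L\to\infty$ and $\log(d/s)/L\to1$. If $q>0$, then $s\to\infty$, and $\sigma=0$ is allowed. If $q=0$, then $\sigma>0$ and $\tau s=O(1)$.

The requirement $\log(d/s)\sim L$ only serves to specify $L$. For $q=0$ one may take $L=\log(d/R)$. For $q>0$ one may take
$$L=\log\frac{d}{\min\{R(n/\sigma^2)^{q/2},\ n\}},$$
since the denominator lies between $s$ and $2Ls$.

The risk will be expressed through
$$\Psi=\begin{cases}(\sigma^q+qt/2)^{2/q}-\sigma^2,&q>0,\\ \sigma^2(e^{\tau s}-1),&q=0.\end{cases}\tag{1}$$
Considering the cases $t\le\sigma^q$ and $t>\sigma^q$ separately, one finds
$$h:=\frac{\Psi}{\sigma^2+\Psi}\asymp\tau s,\qquad\text{and}\qquad \Psi\asymp R^{2/q}s^{1-2/q}\ \text{ if }q>0.\tag{2}$$
In particular, $nh\asymp sL\to\infty$ and $s/n=o(h)$.

### 2.1 Assumptions on design matrices

**Assumption 2 (Normalization).** $\Gamma_{jj}=1$ for all $j$.

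**Assumption 3 (Upper sparse eigenvalues).** There are a constant $\Lambda$ and a sequence $\omega\to\infty$ such that every principal submatrix of $\Gamma$ of size at most $\omega s$ has operator norm at most $\Lambda$.

The sequence $\omega$ may grow arbitrarily slowly. Strongly correlated columns, and even duplicated ones, are allowed. Assumption 3 is not comparable with the restricted curvature condition of [16], which bounds eigenvalues from below.

### 2.2 Risks for Gaussian designs

**Theorem 1.** *Consider a Gaussian design under Assumption 1.*

**(a) Upper bound.** *If $q=0$, or if Assumptions 2 and 3 hold, then $\mathcal M\le(1+o(1))\Psi$.*

**(b) Lower bound.** *If Assumption 2 holds and $\|\Gamma\|_{\rm op}=O(1)$, then $\mathcal M\ge(1-o(1))\Psi$.*

*Consequently, $\mathcal M\sim\Psi$ whenever $\Gamma$ has unit diagonal and bounded operator norm.*

### 2.3 Risks for fixed designs

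For a fixed design, least squares gives $\mathcal M\le\sigma^2$ without any sparsity. We consider the regime $\tau s\to0$, in which the risk is negligible compared with this bound.

**Theorem 2.** *Consider a fixed design under Assumption 1, and suppose that $\tau s\to0$.*

**(a) Upper bound.** *If $q=0$, or if Assumptions 2 and 3 hold, then*
$$\mathcal M\le(1+o(1))\,R\,(2\sigma^2L/n)^{1-q/2}.$$

**(b) Lower bound.** *If Assumptions 2 and 3 hold, then*
$$\mathcal M\ge(1-o(1))\,R\,(2\sigma^2L/n)^{1-q/2}.$$

When $\tau s\to0$, we have $R(2\sigma^2L/n)^{1-q/2}=\sigma^2\tau s\sim\Psi$, so the two theorems agree in this regime.

### 2.4 Some intuition

The following heuristic explains (1). Take $\Gamma=I$, and let $T_k$ be the sum of squares of all but the $k$ largest entries of $\beta$. Naming those $k$ entries costs about $kL$ nats, and the others act as extra noise of variance $T_k$. If the error stays above $M$, then each observation reveals at least $\frac12\log\frac{\sigma^2+M}{\sigma^2+T_k}$ nats about the named entries. The total cannot exceed $kL$, which suggests
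$$\sigma^2+M\le\min_k\,(\sigma^2+T_k)e^{\tau k}.$$
An adversary with an $\ell_q$ budget does best by making all terms in this minimum equal. The least favorable amplitudes therefore form a geometric sequence, and summing their $q$th powers gives (1). When $\tau s\to0$ the sequence is nearly constant, as in the sequence model.

## 3 Some consequences

### 3.1 Connections with the normal sequence model

For $X=\sqrt n\,I$, Theorem 2 is the squared-error formula of [4]. The theorem shows that the same constant governs every design satisfying Assumptions 2 and 3. For a Gaussian design with $q>0$, that formula is asymptotically exact only when $t/\sigma^q\to0$, and it has the right order only when $t/\sigma^q$ is bounded.

### 3.2 Random Gaussian design

**Corollary 1.** *For a Gaussian design with $\Gamma=I$, under Assumption 1, the minimax $\ell_2$-risk is asymptotic to*
$$\begin{aligned}
&\sigma^2\big((d/s)^{2s/n}-1\big)&&\text{if }q=0,\\
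&\sigma R\sqrt{2L/n}+R^2L/(2n)&&\text{if }q=1,\\
&(qR/2)^{2/q}\big(2\log(d/n)/n\big)^{2/q-1}&&\text{if }q>0\text{ and }\sigma=0.
\end{aligned}$$

In the last case, Assumption 1 says only that $d/n\to\infty$ and $\log(d/n)=o(n)$. For $q=0$, Theorem 1(a) places no condition on $\Gamma$. The first expression is therefore also the asymptotic prediction risk for the worst covariance, which is the quantity studied in [21].

### 3.3 Comparison to $\ell_1$-based methods

Suppose that $\sigma=0$, $\Gamma=I$ and $n/d\to0$ slowly. By [5], optimally tuned $\ell_1$-penalized least squares has worst-case squared error asymptotic to $R^{2/q}(2\log(d/n)/n)^{2/q-1}$. By Corollary 1, this exceeds the minimax risk by exactly the factor $(2/q)^{2/q}$. The factor is $4$ on the $\ell_1$-ball and $256$ for $q=1/2$.

## 4 Proofs of main results

**Basic steps for lower bounds.** For Gaussian designs, we choose a prior that nearly attains channel capacity at a sample size slightly above $n$. This is possible only if almost none of the signal is predictable from $n$ samples. For fixed designs, we show that no short list of coordinates captures a positive fraction of a random support.

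**Basic steps for upper bounds.** Both bounds start from a weighted family of supports. For fixed designs, we then use the relation between mutual information and mean-square error. For Gaussian designs, we estimate the conditional law of the response, show that this confines $\beta$ to a neighborhood of an affine space of bounded dimension, and run least squares on that space.

Each proof fixes an accuracy parameter $\varepsilon$ or $\eta$, which is sent to zero at the end. Constants $c,C$ do not depend on it unless stated. The symbols $o$ and $O$ refer to a fixed accuracy and are uniform in $\beta$. Inequalities are asserted for large $n$.

### 4.1 Weighted coverings of $\ell_q$-balls

For $q>0$, call $a_1\ge\dots\ge a_m>0$ *admissible* if $\sum_ia_i^q\le R$, and write $T_k=\sum_{i>k}a_i^2$. The next two lemmas are proved in Appendices A and B.

**Lemma 1.** *If $q,\sigma>0$, then every admissible sequence satisfies*
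$$\min_{0\le k\le m}(\sigma^2+T_k)e^{\tau k}\le\sigma^2+\Psi .$$

**Lemma 2.** *Let $q>0$ and $\eta\in(0,1)$, and let Assumptions 1–3 hold. There are an integer $N=O(s)$ and families $\mathcal S_0,\dots,\mathcal S_N$ of sets of at most $N$ coordinates, with $\log|\mathcal S_k|\le(k+3\eta s)L$, such that the following holds. For each $\beta\in\mathbb B_q(R)$ there is an admissible sequence of length $m\le N$ with*
$$\min_{S\in\mathcal S_k}\|\beta-\beta_S\|_\Gamma\le\sqrt{T_k}+2\eta\sqrt\Psi\qquad(0\le k\le m).$$

**Proposition 1.** *Let Assumption 1 hold, together with Assumptions 2 and 3 if $q>0$. Suppose that $\Psi=O(\sigma^2)$, and fix $\varepsilon\in(0,1)$. There is a family $\mathcal S$ of sets of size at most $N=O(s)$, with $\log|\mathcal S|=O(sL)$, and there are positive weights with $\sum_S\pi_S\le1$, such that every $\beta\in\mathbb B_q(R)$ has a set $S=S(\beta)\in\mathcal S$ satisfying*
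$$\big(\sigma^2+\|\beta-\beta_S\|_\Gamma^2\big)\,\pi_S^{-2/n}\le\sigma^2+(1+\varepsilon)\Psi.\tag{3}$$

*Proof.* For $q=0$, use uniform weights on the sets of size $s$. Then $\pi_S^{-2/n}\le e^{(1+o(1))\tau s}$, which gives (3).

For $q>0$, let $\mathcal S=\bigcup_k\mathcal S_k$, and spread mass $1/(N+1)$ uniformly over each $\mathcal S_k$. Then $\pi_S^{-2/n}\le e^{\tau k+4\eta\tau s}$ for $S\in\mathcal S_k$. Given $\beta$, let $k$ attain the minimum in Lemma 1 for the sequence supplied by Lemma 2. Then $T_k\le\Psi$ and $e^{\tau k}\le1+\Psi/\sigma^2\le C$. For the best $S\in\mathcal S_k$, the left side of (3) is at most
$$(\sigma^2+T_k+8\eta\Psi)e^{\tau k}e^{4\eta\tau s}\le(\sigma^2+\Psi+C\eta\Psi)(1+C\eta h)\le\sigma^2+(1+C'\eta)\Psi .$$
Choose $\eta$ small. ∎

### 4.2 Proof of lower bounds

#### 4.2.1 Proof of Theorem 1(b)

By passing to subsequences, we may treat two cases separately. In Steps 1–3 we assume that $q=0$ or $\sigma^q\ge t/L$. Then $\Psi/\sigma^2\le L^{O(1)}$, so with $\delta=e^{-\sqrt L}$ we have
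$$\log(1+\Psi/\sigma^2)=O(h\log L),\qquad \delta\Psi/\sigma^2=o(h).\tag{4}$$

**Step 1: The prior.** We use the paving theorem [14, Theorem 6.1]. It states that for a symmetric matrix $A$ with zero diagonal and $u\in(0,1)$, the coordinates can be split into at most $Cu^{-4}$ classes, on each of which the principal submatrix has norm at most $u\|A\|_{\rm op}$. Applied to $\Gamma-I$, it gives a set $\mathcal I$ of at least $de^{-O(\sqrt L)}$ coordinates whose covariance $\Gamma_0$ satisfies $\|\Gamma_0-I\|_{\rm op}\le\delta$.

Fix a small $\varepsilon>0$ and set
$$m=\lceil(1+\varepsilon)n\rceil,\qquad B=\lceil e^{(1-\varepsilon)L}\rceil,\qquad \tau_1=\frac{2\log B}{m},\qquad \sigma_1^2=(1+\delta)\sigma^2,$$
$$a_j^2=\sigma_1^2(e^{\tau_1}-1)e^{\tau_1(j-1)}.$$
If $q=0$, let $k=s$. Otherwise let $k$ be the largest integer with $\sum_{j\le k}a_j^q\le(1-\varepsilon)R$. We claim that the energy $\mathcal E=\sum_{j\le k}a_j^2=\sigma_1^2(e^{\tau_1k}-1)$ satisfies
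$$(1-C\varepsilon)\Psi\le\mathcal E\le\Psi.\tag{5}$$

For $q=0$, this follows from $\tau_1/\tau\to(1-\varepsilon)/(1+\varepsilon)$ and $\tau s=O(1)$. For $q>0$, we have $\tau_1\le\tau\le1/s\to0$, and summing the geometric series gives
$$\sigma^q(e^{q\tau_1k/2}-1)\le\tfrac q2(\alpha+o(1))\,t\le\sigma^q(e^{q\tau_1(k+1)/2}-1),\qquad \alpha=(1-\varepsilon)\Big(\frac{1-\varepsilon}{1+\varepsilon}\Big)^{1-q/2}.$$
The second inequality implies $k+1\ge cs\to\infty$. The ratio of the two outer terms is at most $e^{q\tau_1/2}+1/k\to1$. Hence $\mathcal E=(1+\delta)\Phi((\alpha+o(1))t)$, where $\Phi(x)=(\sigma^q+qx/2)^{2/q}-\sigma^2$. The formula $\Phi'(x)=(\sigma^q+qx/2)^{2/q-1}$ gives $u^{2/q}\Phi(t)\le\Phi(ut)\le u\Phi(t)$ for $u\in[0,1]$, and (5) follows.

By (2), (4) and (5), $k=O(s\log L)$, and so $kB=o(|\mathcal I|)$. Choose $k$ disjoint blocks of size $B$ in $\mathcal I$. Draw $J_j$ uniformly from block $j$, independently over $j$, and put $\beta=\sum_ja_je_{J_j}\in\mathbb B_q(R)$. This is a sparse superposition code with the exponential power allocation of Joseph and Barron [10].

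**Step 2: The information in $m$ samples.** First consider $y'=G\beta+\sigma_1w'$, where $G$ is an $m\times|\mathcal I|$ standard Gaussian matrix. The chain rule gives
$$I(\beta;y'\mid G)=\sum_jI(J_j;\ y',G,J_{j+1},\dots,J_k).$$
In the $j$th term, subtract the known contributions of the later blocks from $y'$, and retain only the result and the columns of block $j$. This cannot increase the information. What remains is a Gaussian channel with $B$ independent Gaussian codewords and noise variance $\sigma_1^2+\sum_{i<j}a_i^2=\sigma_1^2e^{\tau_1(j-1)}$.

Its signal-to-noise ratio is $e^{\tau_1}-1$. The information density $\imath$ between the sent codeword and the output therefore has mean $m\tau_1/2=\log B$ and variance $m(1-e^{-\tau_1})\le2\log B$. Jensen's inequality over the $B-1$ unsent codewords bounds the information below by
$$-\mathbb E\log(B^{-1}+e^{-\imath})\ \ge\ \mathbb E\min\{\imath,\log B\}-\log2\ \ge\ \log B-\sqrt{2\log B}-\log 2 .$$
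Since $k\sqrt L=o(sL)=o(nh)$, summing over $j$ gives
$$I(\beta;y'\mid G)\ge\tfrac m2\log(1+\mathcal E/\sigma_1^2)-o(nh).$$

In the actual model with $m$ samples, write $X_{\mathcal I}=G\Gamma_0^{1/2}$. Let $y''=G(\Gamma_0^{1/2}-I)\beta+\sqrt\delta\,\sigma w''$ with fresh noise $w''$. Then $y-y''$ has the form of $y'$, and $y,y''$ are independent given $(G,\beta)$. Therefore
$$I(\beta;y'\mid G)\le I(\beta;y\mid G)+I(\beta;y''\mid G)\le I(\beta;X,y)+\frac{m\delta\mathcal E}{2\sigma^2}.$$
Together with (4), this yields
$$I(\beta;X,y)\ge\tfrac m2\log(1+\mathcal E/\sigma^2)-o(nh).\tag{6}$$

**Step 3: From information to risk.** We use information increments, as in [17, 18]. Let $M_i$ be the Bayes risk after $i$ observations. It is nonincreasing in $i$, and $M_0\le(1+\delta)\mathcal E$. Observation $i+1$ has mean squared prediction error $\sigma^2+M_i$. Since Gaussians maximize entropy,
$$I(\beta;X,y)\le\sum_{i<m}\tfrac12\log\Big(1+\frac{M_i}{\sigma^2}\Big)\le\tfrac n2\log\Big(1+\frac{\mathcal E}{\sigma^2}\Big)+\tfrac{m-n}2\log\Big(1+\frac{M_n}{\sigma^2}\Big)+o(nh).$$
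Comparison with (6) gives $\log(\sigma^2+M_n)\ge\log(\sigma^2+\mathcal E)-o(h)$. Hence
$$\mathcal M\ge M_n\ge\mathcal E-o(\Psi)\ge(1-C\varepsilon-o(1))\Psi .$$

**Step 4: Very small noise.** Now let $q>0$ and $\sigma<\sigma_0:=(t/L)^{1/q}$. Replacing $\sigma$ by $\sigma_0$ leaves $s=1/\tau$ unchanged and multiplies $\Psi$ by $1+o(1)$. Also $\sigma_0^2=o(\Psi)$. Draw $\beta$ from the prior built for noise level $\sigma_0$, and let $M_n$ be its Bayes risk at that level.

We supply the missing noise through small coefficients. Since $n=2sL=o(|\mathcal I|)$, there is a set $J\subset\mathcal I$ of $4n$ coordinates outside the blocks. Let $\beta'$ have independent $N(0,8\sigma_0^2/n)$ entries on $J$ and vanish elsewhere. With probability at least $1-e^{-cn}$ we have $\|\beta'\|_2\le8\sigma_0$. In that case
$$\|\beta'\|_q^q\le(4n)^{1-q/2}(8\sigma_0)^q=O(RL^{-q/2})\le\varepsilon R,$$
so $\beta+\beta'\in\mathbb B_q(R)$.

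An $n\times4n$ standard Gaussian matrix has least singular value at least $\sqrt n/2$ with probability at least $1-e^{-n/8}$ [3, Theorem II.13]. Thus $X_JX_J^T\succeq(n/8)I$ with at least this probability. For such $X$, the vector $X\beta'+\sigma w$ is Gaussian with covariance at least $\sigma_0^2I$. Data generated by $\beta+\beta'$ can then be simulated from data generated by $\beta$ at noise level $\sigma_0$.

Let $\widehat\beta$ be any estimator, applied to the data generated by $\beta+\beta'$. Every point of the ball has $\Gamma$-norm at most $R^{1/q}$, so by projection we may assume the same of $\widehat\beta$. Discarding the two exceptional events and using the triangle inequality in $L^2$, we find that the maximal risk of $\widehat\beta$ has square root at least
$$\big(M_n-CR^{2/q}e^{-cn}\big)^{1/2}-\big(\mathbb E\|\beta'\|_\Gamma^2\big)^{1/2}.$$
Here $\mathbb E\|\beta'\|_\Gamma^2=32\sigma_0^2=o(\Psi)$, and $R^{2/q}\le C\Psi n^{2/q}$ by (2). The bound from Step 3 completes the proof. ∎

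#### 4.2.2 Proof of Theorem 2(b)

Let $k=\lfloor s\rfloor$, $B=\lfloor d/k\rfloor$ and $a^2=(1-\varepsilon)\sigma^2\tau$. In each of $k$ disjoint blocks of size $B$, independently place one entry $\pm a$, with a uniform sign and a uniform location $J_\ell$. Then $\beta\in\mathbb B_q(R)$ and $\mathbb E\|\beta\|_\Gamma^2=ka^2$. Let $\widehat\beta$ be the posterior mean and put $z=\Gamma\widehat\beta$. The Bayes risk is $ka^2-\mathbb E\langle\beta,z\rangle$, so it suffices to prove that $\mathbb E\langle\beta,z\rangle=o(ka^2)$.

Let $H$ index the $p=\lfloor s\min\{\omega,L\}\rfloor$ entries of $z$ that are largest in absolute value. By convexity, $\|\widehat\beta\|_\Gamma\le a\sqrt{\Lambda k}$. Assumption 3 then gives $\|z_H\|_2\le\sqrt\Lambda\|\widehat\beta\|_\Gamma\le\Lambda a\sqrt k$. Entries outside $H$ are at most $\|z_H\|_2/\sqrt p$ in absolute value, so
$$\langle\beta,z\rangle\le\Lambda ka^2\Big(\sqrt{|H\cap\operatorname{supp}\beta|/k}+\sqrt{k/p}\Big).\tag{7}$$

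Fix a block $\ell$. Compare the law of $(\beta,y)$ with the law in which this block is omitted from the mean of $y$. Under the second law, $J_\ell$ is independent of $H$. Under the first, the log-likelihood ratio is normal with mean $(1-\varepsilon)L$ and variance $2(1-\varepsilon)L$. It follows that
$$\mathbb P\big(J_\ell\in H,\ |H\cap\text{block }\ell|\le L^2\big)\le o(1)+e^{(1-\varepsilon/2)L}L^2/B=o(1),$$
uniformly in $\ell$. At most $p/L^2=o(k)$ blocks contain more than $L^2$ points of $H$. Thus $\mathbb E|H\cap\operatorname{supp}\beta|=o(k)$. Since $k/p\to0$, the claim follows from (7). ∎

### 4.3 Proof of achievability results

#### 4.3.1 Proof of Theorem 1(a)

The main tool is the following result, proved in Appendix C. Distances and dimensions refer to $\|\cdot\|_\Gamma$, modulo its null space.

**Proposition 2.** *Fix $A\ge1$ and $\varepsilon\in(0,1)$. There are $k_0$ and $C_0$, depending only on $(A,\varepsilon)$, with the following property. Consider any Gaussian design with $\sigma=1$. Let $0<\psi\le A$, and let $\mathcal B$ be a finite family of vectors with positive weights satisfying $\sum_b\pi_b\le1$. From $m$ observations one can construct an affine space $\widehat V$ of dimension at most $k_0$ such that*
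$$\mathbb P_\beta\big(\operatorname{dist}^2(\beta,\widehat V)>(1+\varepsilon)\psi\big)\le\frac{C_0}{m\psi}$$
*for every $\beta$ with*
$$\max_{b}\|b-\beta\|_\Gamma^2\le A\psi,\qquad \min_b\big(1+\|b-\beta\|_\Gamma^2\big)\pi_b^{-2/m}\le1+\psi.\tag{8}$$

We may assume that $\Psi=O(\sigma^2)$. This is automatic for $q=0$. For $q>0$, add independent noise to raise $\sigma^q$ to $\max\{\sigma^q,\eta t\}$, where $\eta\in(0,1)$. This leaves $s$ unchanged and multiplies $\Psi$ by at most $(1+2\eta/q)^{2/q}$. It therefore suffices to prove the bound for each fixed $\eta$.

Rescale so that $\sigma=1$; then $h\asymp\Psi$. Fix $\varepsilon\in(0,1/4)$. Split the sample into three parts of sizes $n_1=\lfloor\varepsilon n\rfloor$, $m=n-2n_1$ and $n_1$.

For each set $S$ from Proposition 1, let $\mathcal N_S$ be a maximal $\varepsilon\sqrt\Psi$-separated set of vectors supported on $S$. By comparing volumes, any ball of radius $r\sqrt\Psi$ contains at most $(1+2r/\varepsilon)^N$ of its points. For $S=S(\beta)$, (3) gives $\|\beta-\beta_S\|_\Gamma^2\le2\Psi$. Hence some $b_0\in\mathcal N_S$ satisfies
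$$\Delta_0^2:=\|\beta-b_0\|_\Gamma^2\le\|\beta-\beta_S\|_\Gamma^2+4\varepsilon\Psi\le9\Psi.\tag{9}$$

**Step 1: A pilot estimate.** Let $\widetilde\beta$ minimize the residual sum of squares on the first part over $\bigcup_S\mathcal N_S$. A minimizer exists almost surely because $n_1\ge N$.

Consider $b$ with $\Delta=\|\beta-b\|_\Gamma\ge r\sqrt\Psi$, where $r\ge6$. Let $e$ and $e_0$ be the residuals of $b$ and $b_0$ on one observation, and put $U=e-e_0$ and $V=e+e_0$. These variables are jointly Gaussian, with
$$\mathbb EUV=\Delta^2-\Delta_0^2,\qquad \operatorname{Var}U\le(\Delta+\Delta_0)^2,\qquad\operatorname{Var}(V\mid U)\le4(1+\Delta_0^2).$$
Their correlation $\rho$ is therefore positive and satisfies
$$\frac1{1-\rho^2}\ge1+\frac{(\Delta-\Delta_0)^2}{4(1+\Delta_0^2)}\ge1+\frac{hr^2}{144}\ge\Big(\frac r{12}\Big)^{2h}.$$
After standardizing $U$ and $V$, we have $\mathbb Ee^{-\lambda UV}=((1+\lambda\rho)^2-\lambda^2)^{-1/2}$. Take $\lambda=\rho/(1-\rho^2)$. Chernoff's bound shows that $b$ fits at least as well as $b_0$ with probability at most $(1-\rho^2)^{n_1/2}$.

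Now $n_1h\ge c_\varepsilon sL$ for some $c_\varepsilon>0$. A union bound gives
$$\mathbb P\big(r\sqrt\Psi\le\|\widetilde\beta-\beta\|_\Gamma<2r\sqrt\Psi\big)\le|\mathcal S|(1+4r/\varepsilon)^N(r/12)^{-c_\varepsilon sL}\le r^{-c_\varepsilon sL/2}$$
for all $r$ at least a constant $r_0=r_0(\varepsilon)$. Let $\mathcal G=\{\|\widetilde\beta-\beta\|_\Gamma<r_0\sqrt\Psi\}$. Summing over $r=2^jr_0$ yields
$$\mathbb E\big[\|\widetilde\beta-\beta\|_\Gamma^2\,\mathbf 1_{\mathcal G^c}\big]=o(\Psi).\tag{10}$$

**Step 2: Reduction to bounded dimension.** For each $S$, list the points of $\mathcal N_S$ within $(r_0+3)\sqrt\Psi$ of $\widetilde\beta$, and give each the weight
$$\pi'_S=\pi_S\,\big(1+2(r_0+3)/\varepsilon\big)^{-N}.$$
The total weight is at most one. On $\mathcal G$, the list contains $b_0$, and all its points lie within $(2r_0+3)\sqrt\Psi$ of $\beta$.

For $S=S(\beta)$, (3) gives $\pi_S^{-2/n}\le1+2\Psi$. Also $n/m-1\le4\varepsilon$ and $N/m=o(\Psi)$. Therefore
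$$(\pi'_S)^{-2/m}\le\pi_S^{-2/n}(1+8\varepsilon\Psi)(1+o(\Psi)).$$
By (3) and (9), condition (8) holds on $\mathcal G$ with $\psi=(1+C\varepsilon)\Psi$ and a constant $A=A(\varepsilon)$.

Apply Proposition 2 to the second part of the sample, conditionally on the first. Let $\widetilde V$ be the affine hull of $\widehat V$ and $\widetilde\beta$, or $\{\widetilde\beta\}$ if the list is empty. Put $\Delta_1=\operatorname{dist}(\beta,\widetilde V)$, so that $\Delta_1\le\|\widetilde\beta-\beta\|_\Gamma$ always. Since $m\psi\to\infty$, (10) gives
$$\mathbb E\Delta_1^2\le(1+\varepsilon)\psi+r_0^2\Psi\,\frac{C_0}{m\psi}+o(\Psi)\le(1+C\varepsilon+o(1))\Psi .$$

**Step 3: Least squares.** Let $\widehat\beta$ be the least-squares estimator on $\widetilde V$, computed from the third part. Put $k=\dim\widetilde V\le k_0+1$. The difference between $\beta$ and its projection onto $\widetilde V$ contributes Gaussian noise that is independent of the $k$ regressors. The formula for the mean of an inverse Wishart matrix therefore gives
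$$\mathbb E\big[\|\widehat\beta-\beta\|_\Gamma^2\mid\widetilde V\big]=\Delta_1^2+(1+\Delta_1^2)\frac{k}{n_1-k-1}.$$
As $1/n=o(\Psi)$, the risk is at most $(1+C\varepsilon+o(1))\Psi$, uniformly over the ball. ∎

#### 4.3.2 Proof of Theorem 2(a)

Take $\sigma=1$. For estimating a Gaussian mean in a subset of $\mathbb R^n$ under squared error, the minimax risk is the supremum of the Bayes risks over finitely supported priors [9, Chapter 4 and Appendix A]. Fix such a prior for $\beta$, and let $S=S(\beta)$ be given by Proposition 1. Since $e^x\ge1+x$, (3) implies
$$n\|\beta-\beta_S\|_\Gamma^2+2\log(1/\pi_S)\le(1+\varepsilon)n\Psi.\tag{11}$$

Let $y_\gamma=\sqrt\gamma X\beta+w$, and let $\operatorname{mmse}(\gamma)$ be the Bayes squared error for estimating $X\beta$ from $y_\gamma$. This function is nonincreasing, and $\frac{d}{d\gamma}I(\beta;y_\gamma)=\frac12\operatorname{mmse}(\gamma)$ by [6]. The same identity holds conditionally on $S$. Projecting $y_\gamma/\sqrt\gamma$ onto the span of the columns in $S$ shows that
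$$\operatorname{mmse}(\gamma\mid S)\le n\,\mathbb E\|\beta-\beta_S\|_\Gamma^2+N/\gamma .$$
Moreover $I(\beta;y_\gamma)=I(S;y_\gamma)+I(\beta;y_\gamma\mid S)$, and $0\le I(S;y_\gamma)\le\mathbb E\log(1/\pi_S)$. Integrating over $\gamma\in[1/L,1]$ gives
$$(1-1/L)\operatorname{mmse}(1)\le2\,\mathbb E\log(1/\pi_S)+n\,\mathbb E\|\beta-\beta_S\|_\Gamma^2+N\log L .$$
By (11) and $N\log L=o(n\Psi)$, the Bayes risk $\operatorname{mmse}(1)/n$ is at most $(1+\varepsilon+o(1))\Psi$, uniformly over priors. ∎

## 5 Discussion

Under bounded correlation, the minimax prediction risk over an $\ell_q$-ball is given to first order by a formula that does not involve the correlations. For Gaussian designs, this formula connects the Donoho–Johnstone constant, the exponential growth found by Verzelen, and noiseless compressed sensing.

Several questions remain. We obtain the exact $\ell_2$-risk only for $\Gamma=I$, and we do not treat the other $\ell_p$-losses considered in [16]. For $q=0$, the regime $s\log(d/s)/n\to\infty$ is not covered. Our estimators use the parameters of the problem and are not computationally efficient. In particular, we do not know whether a polynomial-time method can gain any part of the factor $(2/q)^{2/q}$ over the Lasso.

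## Appendix A. Proof of Lemma 1

Let $V$ be the minimum, and put $x_*=\tau^{-1}\log(V/\sigma^2)\in[0,m]$. Define $g(x)=\tau Ve^{-\tau x}\mathbf 1\{x\le x_*\}$ and $g_i=\int_{i-1}^ig$. For every $k$,
$$\sum_{i>k}g_i=(Ve^{-\tau k}-\sigma^2)_+\le T_k .$$
Concavity of $x^{q/2}$ gives
$$\sum_ig_i^{q/2}\le\sum_ia_i^q+\frac q2\sum_ia_i^{q-2}(g_i-a_i^2)\le R .$$
The last step is summation by parts: the weights $a_i^{q-2}$ are positive and nondecreasing, and all tail sums of $g_i-a_i^2$ are nonpositive. On the other hand, by Jensen's inequality,
$$\sum_ig_i^{q/2}\ge\int_0^{x_*}g^{q/2}=\frac2q\,\tau^{q/2-1}(V^{q/2}-\sigma^q).$$
Thus $V^{q/2}\le\sigma^q+qt/2$. ∎

## Appendix B. Proof of Lemma 2

Strong correlations are handled by splitting the support into graph components, as in [8]. Weak correlations are handled by a short fingerprint that reveals many coordinates, in the spirit of [12]. We find the fingerprint by Maurey's sampling method [15].

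**Truncation.** Let $N=\lceil Ks\rceil$, with $K\ge1$ a constant. Let $H$ index the $N$ largest entries of $\beta$ in absolute value, omitting zeros. Split all the sorted entries into consecutive blocks of size $N$, and let $R_i$ be the sum of $|\beta_j|^q$ over block $i$. Block $i+1$ has Euclidean norm at most $N^{1/2-1/q}R_i^{1/q}$. By Assumption 3, the inequality $q\le1$, and (2),
$$\|\beta-\beta_H\|_\Gamma\le\sqrt\Lambda\,N^{1/2-1/q}R^{1/q}\le\eta\sqrt\Psi\tag{12}$$
once $K=K(\eta)$ is large.

Put $\nu=(R/(\eta s))^{1/q}$, so that $N\nu^2=O(\Psi)$. Choose positive constants $\theta<1$, $\gamma$, $\rho\le1/2$ and $\delta$, in this order, such that
$$2\theta N\nu^2\le\eta^2\Psi,\qquad\gamma=\frac{\theta^2}{100\Lambda^2},\qquad\frac{4\rho N}{\gamma^2}\le\eta s,\qquad\delta=\theta\rho .$$

**Clusters.** Join distinct coordinates $i,j$ when $|\Gamma_{ij}|>\delta$. By Assumption 3, this graph has degrees at most $\Lambda^2/\delta^2$. Call the connected components of the subgraph induced on $H$ *clusters*. Order them as $C_1,\dots,C_m$ so that $a_i=\|\beta_{C_i}\|_1$ is nonincreasing. This sequence is admissible because $q\le1$. Also $\|\beta_{C_i}\|_\Gamma\le a_i$, and $a_i\le\nu$ for $i\ge\eta s$.

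A *fingerprint* is a vector $g\in\{0,\pm1\}^d$ with at most $2\rho N/\gamma\le N$ nonzero entries. Put $F(g)=\{j:|(\Gamma g)_j|>\delta/2\}$. Then $|F(g)|\le4\Lambda^2N/\delta^2$. Otherwise, the support of $g$ together with $\lfloor4\Lambda^2N/\delta^2\rfloor+1$ points of $F(g)$ would violate Assumption 3.

**Claim.** *Let $U$ be a union of clusters with indices above $k+\eta s$, and let $u=\beta_U$. If $\|u\|_\Gamma^2>T_k+\eta^2\Psi$, then some fingerprint satisfies $|F(g)\cap U|\ge\gamma N/2$.*

For $j\in U$, let $C(j)$ be its cluster and put $z_j=\sum_{i\in U\setminus C(j)}\Gamma_{ji}u_i$. The map $u\mapsto z$ is a difference of two positive semidefinite matrices of norm at most $\Lambda$, so $\|z\|_2\le\Lambda\nu\sqrt N$. By hypothesis,
$$\langle u,z\rangle=\|u\|_\Gamma^2-\sum_{C_i\subset U}\|u_{C_i}\|_\Gamma^2>2\theta N\nu^2 .$$
Let $J=\{j\in U:|z_j|>\theta\nu\}$. Then $\langle u,z\rangle\le\theta N\nu^2+\Lambda\nu^2\sqrt{|J|N}$, and so $|J|\ge100\gamma N$.

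Independently for each $i$, let $g_i=\operatorname{sign}(u_i)$ with probability $\rho|u_i|/\nu$, and let $g_i=0$ otherwise. Fix $j\in J$ and put $Z=\sum_{i\in U\setminus C(j)}\Gamma_{ji}g_i$. Its mean $\mu=\rho z_j/\nu$ satisfies $|\mu|>\delta$, and its centered summands are bounded by $\delta$. With $v=\operatorname{Var}Z$,
$$\mathbb EZ^4\le8(\mu^4+\delta^2v+3v^2)\le24(\mathbb EZ^2)^2 .$$
The Paley–Zygmund inequality gives $\mathbb P(|Z|>\delta/2)\ge(3/4)^2/24>1/50$. Independently of $Z$, the vector $g$ vanishes on $C(j)$ with probability at least $1-\rho\ge1/2$. Hence $\mathbb P(j\in F(g))\ge1/100$, and $\mathbb E|F(g)\cap U|\ge\gamma N$.

By Markov's inequality, $g$ fails to be a fingerprint with probability at most $\gamma/2$. That event contributes at most $\gamma N/2$ to the expectation. This proves the claim.

**Construction and counting.** Given $k$, start with $U$ equal to the union of all clusters with indices above $k+\eta s$. While the claim applies, delete from $U$ every cluster that meets the resulting set $F(g)$. This stops after at most $2/\gamma$ rounds. Put $S=H\setminus U$. By the stopping rule and (12),
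$$\|\beta-\beta_S\|_\Gamma\le\sqrt{T_k}+2\eta\sqrt\Psi .$$

Let $\mathcal S_k$ consist of all sets obtained in this way as $\beta$ varies. Each such set is determined by:

1. one vertex from each of the at most $k+\eta s$ clusters excluded at the start;
2. at most $2/\gamma$ fingerprints;
3. the subset $F(g)\cap S$ of $F(g)$, for each of these fingerprints;
4. the answers to the questions "is this neighbor in $S$?" in a breadth-first search of $S$ started from the vertices in items 1 and 3.

Items 3 and 4 take $O(s)$ bits. For $1\le r=O(s)$, the logarithm of the number of signed sets of size at most $r$ is at most $r\log(2ed/r)\le rL+o(sL)$. Therefore
$$\log|\mathcal S_k|\le(k+\eta s+4\rho N/\gamma^2)L+o(sL)\le(k+3\eta s)L.\qquad∎$$

## Appendix C. Proof of Proposition 2

Let $P_\beta$ be the law of one observation $(x,y)$ when $\sigma=1$, and let $D$ denote Kullback–Leibler divergence. We first show that no single law is close to many regression models in affinely independent directions.

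**Lemma 3.** *Suppose that each $\beta_j$, $1\le j\le k$, has squared distance at least $a>0$ from the affine hull of $\beta_0,\dots,\beta_{j-1}$. Then every law $p$ of $(x,y)$ satisfies*
$$\sum_{j=0}^kD(P_{\beta_j}\|p)\ge\frac k2\log(1+a)-a\log(k+1).$$

*Proof.* Let $\bar P_j$ be the average of $P_{\beta_0},\dots,P_{\beta_j}$. It minimizes $\sum_{i\le j}D(P_{\beta_i}\|\cdot)$; call the minimum $F_j$. As in the "be the leader" argument [11], we have $F_j\ge F_{j-1}+D(P_{\beta_j}\|\bar P_j)$. It is therefore enough to prove that
$$D(P_{\beta_j}\|\bar P_j)\ge\tfrac12\log(1+a)-\frac a{j+1}.\tag{13}$$

Let $v$ be the projection of $\beta_j$ onto the preceding affine hull, and let $r=\|\beta_j-v\|_\Gamma\ge\sqrt a$. With an independent standard normal $w'$, define
$$z=\frac{\langle x,\beta_j-v\rangle}{r},\qquad\zeta=\frac{\sqrt a}{r}\big(y-\langle x,v\rangle\big)+\sqrt{1-a/r^2}\;w' .$$
Under every model, $z$ is standard normal. Under $P_{\beta_i}$ with $i<j$, it is independent of $\zeta$, by orthogonality. Under $P_{\beta_j}$, the variable $\zeta$ is $\sqrt a\,z$ plus independent standard normal noise.

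Let $f(z,\zeta)$ be the conditional density of $z$ given $\zeta$ under $P_{\beta_j}$, divided by the standard normal density of $z$. Independence gives $\mathbb E_{\beta_i}f=1$ for $i<j$. Gaussian integration gives $\mathbb E_{\beta_j}\log f=\frac12\log(1+a)$ and $\mathbb E_{\beta_j}f=1+a$. By the variational formula for divergence,
$$D(P_{\beta_j}\|\bar P_j)\ge\mathbb E_{\beta_j}\log f-\log\mathbb E_{\bar P_j}f=\tfrac12\log(1+a)-\log\Big(1+\frac a{j+1}\Big),$$
which implies (13). ∎

In the rest of this appendix, constants depend on $(A,\varepsilon)$. Put
$$\kappa=\tfrac12\log(1+\psi),\qquad\kappa'=\tfrac12\log\big(1+(1+\varepsilon/2)\psi\big),\qquad a=(1+\varepsilon)\psi .$$
Since $\psi\le A$, both $\kappa'-\kappa$ and $\frac12\log(1+a)-\kappa'$ are at least $c\psi$.

**Estimating the conditional law.** We use the progressive mixture of Barron [1] and Yang and Barron [23], with a separate variance for each component. Set $v_b=(1+\psi)\pi_b^{2/m}$, and discard those $b$ with $v_b<1$. If none remain, then (8) cannot hold, and we return $\{0\}$. Let $Q_b$ be the law under which $x\sim N(0,\Gamma)$ and $y\mid x\sim N(\langle x,b\rangle,v_b)$. Let $p_i$ be the mixture of the $Q_b$ with weights proportional to $\pi_b\prod_{l<i}Q_b(y_l\mid x_l)$, and put $\bar p=m^{-1}\sum_{i\le m}p_i$.

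Let $\beta$ satisfy (8). Writing $g_b=\langle x,\beta-b\rangle$ and $w=y-\langle x,\beta\rangle$, we have
$$\lambda_b:=\log\frac{dP_\beta}{dQ_b}=\frac12\log v_b+\frac{g_b^2+2g_bw}{2v_b}-\frac{v_b-1}{2v_b}\,w^2 .$$
Since $1\le v_b\le1+\psi$ and $\mathbb Eg_b^2\le A\psi$, both $\mathbb E\lambda_b$ and $\mathbb E\lambda_b^2$ are at most $C\psi$. The minimizer $b_*$ in (8) satisfies $v_{b_*}\ge1+\mathbb Eg_{b_*}^2$. It is therefore retained, and
$$\mathbb E\lambda_{b_*}\le\tfrac12\log v_{b_*}=\kappa-m^{-1}\log(1/\pi_{b_*}).$$

Let $\ell_i=\log\frac{dP_\beta}{dp_i}(x_i,y_i)$. Its conditional mean given the past is $D_i=D(P_\beta\|p_i)$. By Jensen's inequality, $\ell_i$ is at most the mixture-weighted average of the $\lambda_b(x_i,y_i)$. Hence $D_i\le C\psi$ and $\mathbb E[(\ell_i)_+^2\mid\text{past}]\le C\psi$. The inequality $\ell_-^2\le2(e^{-\ell}-1+\ell)$ gives $\mathbb E[(\ell_i)_-^2\mid\text{past}]\le2D_i$. So $\ell_i$ has conditional variance at most $C\psi$.

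The predictive densities telescope, giving
$$\prod_ip_i(y_i\mid x_i)\ge\pi_{b_*}\prod_iQ_{b_*}(y_i\mid x_i).$$
Consequently,
$$\sum_iD_i\le m\kappa+\sum_i\big(\lambda_{b_*}(x_i,y_i)-\mathbb E\lambda_{b_*}\big)+\sum_i(D_i-\ell_i).$$
The last two sums are martingales with variance at most $Cm\psi$. By convexity of divergence and Chebyshev's inequality,
$$\mathbb P_\beta\big(D(P_\beta\|\bar p)\ge\kappa'\big)\le\frac{C}{m\psi}.\tag{14}$$

**Constructing the affine space.** Let $\mathcal O=\{u:D(P_u\|\bar p)<\kappa'\}$. This set is open, because $\bar p$ is a finite Gaussian mixture and so the divergence is continuous in $u$. If it is empty, return $\{0\}$.

Otherwise fix an enumeration of $\mathbb Q^d$, and let $\beta_0$ be its first point in $\mathcal O$. As long as possible, let $\beta_j$ be its first point in $\mathcal O$ whose squared distance from the affine hull of $\beta_0,\dots,\beta_{j-1}$ exceeds $a$. If the process reaches $\beta_k$, then Lemma 3 gives $(k+1)\kappa'\ge\frac k2\log(1+a)-a\log(k+1)$. Hence
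$$ck\psi\le\kappa'+a\log(k+1)\le\psi\big(1+2\log(k+1)\big).$$
The process therefore stops with $k\le k_0(A,\varepsilon)$.

Let $\widehat V$ be the final affine hull. Every rational point of $\mathcal O$, and hence every point of $\mathcal O$, lies within squared distance $a$ of $\widehat V$. By (14), $\beta\in\mathcal O$ with probability at least $1-C/(m\psi)$. ∎
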